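\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\de}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\sG}{\mathsf G}
\newcommand{\muc}{\mu_{\mathrm c}}
\newcommand{\mL}{m^{\mathrm{Lan}}}
\setlist[enumerate]{label=(\alph*)}

\begin{document}

\title{Critical exponents of the interacting lattice Bose gas\\ above the upper critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the critical point of Bose--Einstein condensation for lattice bosons with a weak but fixed on-site repulsion, at positive temperature and in the thermodynamic limit. Above the upper critical dimension we prove that the susceptibility has critical exponent $1$ and the critical isotherm has exponent $3$. This applies to the Bose--Hubbard model in $d\ge5$. If the hopping has a suitable power-law tail, we also show that condensation sets in exactly at the critical point, with order parameter exponent $1/2$, and we determine the exponent of the correlation length. Examples are gases with linear dispersion in $d=3$ and with quadratic dispersion in $d\ge5$. The proofs rest on a Lee--Yang theorem and on new correlation inequalities for interacting bosons, valid at every coupling, which we obtain from a representation by bipartite matchings.
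\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Background and summary}

The singularities of the ideal Bose gas at its condensation point have been known since Einstein. They are not expected to survive a repulsive interaction, however weak. The simplest prediction for the interacting gas is Landau's: the condensate is described by one complex number in a quartic potential. For a dispersion relation that behaves as $|p|^s$, Ginzburg's criterion suggests that the resulting critical exponents are exact when the dimension exceeds $2s$.

Deuchert, Nam and Napi\'orkowski \cite{DNN} derived such a one-mode $\Phi^4$-theory for a gas in a fixed volume, with a coupling that vanishes as the particle number grows. They name the computation of critical exponents as one of the key open questions on Bose gases near the transition. Other weak-coupling limits in a fixed volume lead to classical field theories \cite{LNR,FKSS,NZZ}.

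Less is known at fixed coupling in the thermodynamic limit. Condensation has been proved for hard-core lattice bosons at half filling \cite{DLS}, and a recent preprint proves it for dilute hard spheres at low temperature \cite{OAI}. In the normal phase there are cluster expansions \cite{Ue,TKG} and upper bounds on the critical temperature \cite{SU,NNSS}. These results do not describe the critical point. To our knowledge, no critical exponent of the thermal transition has been determined for a Bose gas with a fixed local interaction.

For classical ferromagnets in high dimensions the corresponding theory goes back to Aizenman \cite{Ai}, Fr\"ohlich \cite{Fr}, and Aizenman and Fern\'andez \cite{AF}. See \cite{BHH} for a lace expansion and \cite{Bj} for the quantum Ising model. These works use reflection positivity in space or monotonicity of correlations in the couplings. Neither is available for the Bose gas.

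We prove that the order parameter of a weakly interacting lattice Bose gas agrees, up to constant factors, with the minimizer of
\begin{equation}\label{eq:Landau}
z\mapsto(\muc-\mu)z^2+\tfrac U2z^4-2hz,\qquad z\ge0 .
\end{equation}
Here $U$ is the coupling constant, $h$ is a symmetry-breaking field, and $\muc$ is the exact critical chemical potential of the infinite interacting system. The bounds hold arbitrarily close to $\muc$. On the normal side and at the critical point they only require the dimension to be above the upper critical one. For the lower bound on the condensed side we need a power-law tail in the hopping.

\subsubsection*{Notation}
The letters $c,C$ denote positive constants. They may depend on the dimension, the hopping and the temperature. Except in Sections~\ref{sec:approx} and~\ref{sec:ineq}, they do not depend on $U$, $\mu$, $h$ or the volume. We write $a\asymp b$ if $cb\le a\le Cb$. For a function on the lattice, $\hat f(p)=\sum_xe^{-\mathrm ip\cdot x}f(x)$. The indicator function of the origin is $\delta$.

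\subsection{The many-body quantum model}

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $V=L^d$ and $\Lambda^*=\frac{2\pi}L\Lambda$. On the bosonic Fock space over $\ell^2(\Lambda)$ we have the operators $a_x$, $n_x=a_x^*a_x$ and $\hat a_p=V^{-1/2}\sum_xe^{-\mathrm ip\cdot x}a_x$. The hopping is an even function $J:\mathbb Z^d\to[0,\infty)$ with $\sum_xJ(x)=1$, and
\[
\eps(p)=\sum_xJ(x)(1-\cos p\cdot x)
\]
is its dispersion relation. For $U>0$, $\mu\in\mathbb R$ and $h\ge0$ the Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{p\in\Lambda^*}(\eps(p)-\mu)\hat a_p^*\hat a_p+\frac U2\sum_{x\in\Lambda}n_x(n_x-1)-h\sum_{x\in\Lambda}(a_x+a_x^*).
\end{equation}
We fix $\beta>0$ and denote the Gibbs expectation by $\langle\,\cdot\,\rangle$. The pressure, the density, the order parameter and the number of condensed particles are
\[
P=\frac{\ln\Tr e^{-\beta H}}{\beta V},\qquad\varrho=\langle n_x\rangle,\qquad m=\langle a_x\rangle=\tfrac12\partial_hP,\qquad N_0=\langle\hat a_0^*\hat a_0\rangle\big|_{h=0}.
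\]

The limit $P_\infty=\lim_{L\to\infty}P$ exists by the usual decoupling argument. Indeed, the hopping between different cubes of side $\ell$ is bounded by $\sum_xc_xn_x$ with $V^{-1}\sum_xc_x^2$ small for $L\gg\ell\gg1$, and the repulsion controls $\sum_xn_x^2$. By convexity $m$ increases with $h$, and by Theorem~\ref{thm:ineq} below $m/h$ decreases. Hence $m$ converges for $h>0$ to $m_\infty=\frac12\partial_hP_\infty$, and we can define
\[
m_*(\mu)=\lim_{h\downarrow0}m_\infty(\mu,h),\qquad\chi_\infty(\mu)=\lim_{h\downarrow0}\frac{m_\infty(\mu,h)}h,\qquad\muc=\inf\{\mu:\chi_\infty(\mu)=\infty\}.
\]
These are Bogoliubov's quasi-average, the susceptibility and the critical chemical potential.

We use two assumptions on the hopping.
\begin{itemize}
\item[(A)] $\int_{[-\pi,\pi]^d}\eps(p)^{-2-\sigma}\de p<\infty$ for some $\sigma\in(0,1)$.
\item[(B)] $J(x)\ge c_0(1+|x|)^{-d-\alpha}$ for some $c_0>0$ and $0<\alpha<d/2$.
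\end{itemize}
If $\eps(p)\asymp|p|^s$, then (A) is Ginzburg's condition $d>2s$. In particular it holds for nearest-neighbor hopping, that is, for the Bose--Hubbard model, when $d\ge5$. Assumption (B) gives $\eps(p)\ge c|p|^\alpha$ and therefore implies (A). In $d=3$ it holds for $J\propto(1+|x|)^{-4}$, where $\eps(p)\asymp|p|$. In $d\ge5$ it holds for nearest-neighbor hopping plus an arbitrarily small tail with $2<\alpha<d/2$, where $\eps(p)\asymp p^2$.

\subsection{Main results}

Let $\mL$ be the minimizer of \eqref{eq:Landau}, that is, the largest root of $Uz^3-(\mu-\muc)z=h$. With
\[
\theta=\mu-\muc,\qquad y=(Uh^2)^{1/3},
\]
it satisfies
\begin{equation}\label{eq:mL}
\mL\asymp\frac h{|\theta|+y}\quad\text{if }\theta\le y,\qquad\qquad\mL\asymp\sqrt{\theta/U}\quad\text{if }\theta\ge y.
\end{equation}

\begin{theorem}[Susceptibility and critical isotherm]\label{thm:main}
Assume \textup{(A)} and let $\beta>0$. There is $U_0>0$ such that for $0<U\le U_0$ we have $0\le\muc\le CU$, and the following statements hold.
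\begin{enumerate}
\item For $-1\le\mu<\muc$,
\[
\frac1{\muc-\mu}\le\chi_\infty(\mu)\le\frac{1+CU}{\muc-\mu}.
\]
\item Let $|\theta|\le c$ and $0<y\le c$. Then $m_\infty\le C\mL$, and $m_\infty\asymp\mL$ if $\theta\le y$. In particular,
\[
m_\infty(\muc,h)\asymp(h/U)^{1/3}.
\]
\item For $\mu\le\muc+c$ we have $\limsup_{L\to\infty}N_0/V\le m_*(\mu)^2\le C(\mu-\muc)_+/U$.
\end{enumerate}
\end{theorem}

To state the second result we introduce, at $h=0$, the Duhamel two-point function and the finite-volume susceptibility
\[
g(x)=\int_0^\beta\langle e^{\tau H}a_xe^{-\tau H}a_0^*\rangle\de\tau,\qquad\chi=\hat g(0)=\partial_hm\big|_{h=0}.
\]

\begin{theorem}[Condensate and correlation length]\label{thm:BEC}
Assume \textup{(B)} and let $\beta>0$. There is $U_0>0$ such that the following statements hold for $0<U\le U_0$.
\begin{enumerate}
\item For $\muc<\mu\le\muc+c$,
\[
c\,\frac{\mu-\muc}U\le\liminf_{L\to\infty}\frac{N_0}V\le\limsup_{L\to\infty}\frac{N_0}V\le m_*(\mu)^2\le C\,\frac{\mu-\muc}U.
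\]
\item We have $m_\infty\asymp\mL$ for all $|\theta|\le c$ and $0<y\le c$.
\item Let $-1\le\mu<\muc$ and let $L$ be large enough, depending on $\mu$ and $U$. For all $p\in\Lambda^*$ with $\eps(p)\le c(\muc-\mu)$,
\[
\frac{\hat g(0)}{\hat g(p)}-1\asymp\frac{\eps(p)}{\muc-\mu}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item We mark the usual critical exponents with a hat. Theorem~\ref{thm:main} says that $\hat\gamma=1$ and $\hat\delta=3$. Theorem~\ref{thm:BEC} adds $\hat\beta=1/2$, and $\hat\nu=1/s$ when $\eps(p)\asymp|p|^s$. All four hold with two-sided bounds up to constants.
\item Under (B) the transition is sharp. The point where the susceptibility diverges is also the point where the ordinary Gibbs state, without a symmetry-breaking field, begins to condense.
\item We do not treat quadratic dispersion in $d=3$, where the exponents are believed to be those of the XY model, nor gases in the continuum. For strictly nearest-neighbor hopping in $d\ge5$ we do not prove the lower bound on the condensate or determine $\hat\nu$.
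\end{enumerate}
\end{remark}

\subsection{Discussion of the proof and correlation inequalities}

It is convenient to vary the hopping. Let $t\ge0$ be an even function on $\Lambda$, and replace the first term of \eqref{eq:H} by
\begin{equation}\label{eq:k}
\sum_{x,x'}k(x-x')a_x^*a_{x'},\qquad k=(1-\mu)\delta-t.
\end{equation}
The original model is obtained when $t$ is the periodization of $J$.

Capital letters $X=(x,\tau)$ denote points of $\Lambda\times\mathbb R/\beta\mathbb Z$, and $\int\de X=\sum_x\int_0^\beta\de\tau$. We write $G_h(X_1,\dots,X_r;Y_1,\dots,Y_s)$ for the time-ordered imaginary-time correlation function with creation operators at the $X_i$ and annihilation operators at the $Y_j$. It is nonnegative. At equal times it is understood as a limit. We omit the index if $h=0$, and we put
\begin{align*}
\mathcal U(X_1,X_2;Y_1,Y_2)&=G(X_1;Y_1)G(X_2;Y_2)+G(X_1;Y_2)G(X_2;Y_1)-G(X_1,X_2;Y_1,Y_2),\\
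B&=\int G(X;Y)^2\de Y.
\end{align*}
Thus $\mathcal U$ measures the failure of Wick's rule, and $B$ is the bubble diagram. Note that $\chi=\int G(X;Y)\de Y$.

\begin{theorem}[Correlation inequalities]\label{thm:ineq}
For all $d$, $L$, $t$, $\mu$ and all $\beta,U,h>0$ the following statements hold.
\begin{enumerate}
\item $0\le\mathcal U(X_1,X_2;Y_1,Y_2)\le32U\int G(X_1;Z)G(X_2;Z)G(Z;Y_1)G(Z;Y_2)\de Z$.
\item The partition function, as an entire function of $h$, has only purely imaginary zeros. The ratio $m/h$ is nonincreasing in $h$, and $0\le\chi h-m\le16U\chi^4h^3$.
\item $\chi h-m\ge U\chi^4h^3\,[1-320U(B+\chi^3h^2)]$.
\item $|\partial_\mu(h/m)|\le1$.
\item $G_h(X;Y)\ge m^2$ and $\int(G_h(X;Y)-m^2)\de Y\le m/h$.
\end{enumerate}
\end{theorem}

The two bounds in (a) are bosonic versions of Lebowitz' inequality \cite{Le} and Aizenman's tree diagram bound \cite{Ai}. Lee--Yang theorems are known for quantum spin systems that include hard-core bosons \cite{SF}, and for certain fermionic models \cite{RMZT}. Part (c) shows that the effective quartic coupling stays of order $U$ however large $\chi$ is, as long as $UB$ is small.

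To prove Theorem~\ref{thm:ineq} we discretize time and let each particle choose one of many slots on its site at every step. Forbidding two particles to share a slot reproduces the repulsion in the limit, and it turns the gas into a monomer--dimer model on a bipartite graph. The approximation is in the spirit of Simon and Griffiths \cite{SG}. Matchings were used for quantum spin ferromagnets in \cite{BG}. Superposing two matchings and exchanging their edges along a path is a classical device \cite{HL,ALW}; see \cite{vEL} for a related method for the XY model.

The classical proof of the tree diagram bound uses that correlations decrease when part of the system is removed. This fails here. Instead, we couple several matchings to one common central matching and apply the Cauchy--Schwarz inequality on the space of paths. This yields both (a) and (c).

Part (a) implies $(1-32UB)\,g*g\le\partial_\mu g\le g*g$. From this we deduce that $B$ stays bounded up to $\muc$. Duminil-Copin and Panis \cite{DP} showed for self-avoiding walks that two-sided inequalities of a related kind can replace the lace expansion. Parts (b)--(d) then carry information from $\mu<\muc$ to the critical point and beyond, in the manner of the extrapolation principles of \cite{AF}.

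For Theorem~\ref{thm:BEC} we remove the tail of the hopping and restore it one length scale at a time. Each step is almost a mean-field perturbation, which we treat with a Hamilton--Jacobi equation, compare \cite{BZ}. The induction over scales is modeled on Dyson's hierarchical argument \cite{Dy}. Hutchcroft \cite{Hu} used a flow in the range of the kernel to study critical long-range percolation.

\subsection{Organization of the article}

Section~\ref{sec:match} contains the combinatorial estimates. In Section~\ref{sec:approx} we approximate the Gibbs state by matchings, and in Section~\ref{sec:ineq} we prove Theorem~\ref{thm:ineq}. The bubble diagram is bounded in Section~\ref{sec:bubble}. Section~\ref{sec:exp} proves parts (a) and (b) of Theorem~\ref{thm:main}. The statements on the condensate are proved in Section~\ref{sec:cond}, and the one on the correlation length in Section~\ref{sec:length}.

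\section{Bipartite matchings}\label{sec:match}

Let $\sG$ be a finite bipartite graph with black and white vertices and edge weights $\omega_e\ge0$. We assume that it has a perfect matching of positive weight. For $\xi\ge0$ and a set $S$ of vertices, let
\[
Z_\xi(S)=\sum_{\cM}\xi^{\#\cM}\prod_{e\in\cM}\omega_e,\qquad[S]_\xi=\frac{Z_\xi(S)}{Z_\xi(\emptyset)}.
\]
The sum runs over the matchings of $\sG-S$, and $\#\cM$ is the number of \emph{monomers}, that is, of vertices of $\sG-S$ not covered by $\cM$. A list with a repeated vertex has $[\,\cdot\,]_\xi=0$. By the weight of a matching we always mean its contribution to $[S]_\xi$. Paths are self-avoiding, and $\omega(\gamma)$ is the product of the edge weights along $\gamma$. All statements below remain true with the colors exchanged.

The components of the union of two matchings are doubled edges, cycles and paths, where a single vertex counts as a path. To \emph{switch} a component is to exchange the roles of the two matchings on it. This preserves the product of the edge weights.

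\subsection{Two matchings}

The identity in \eqref{eq:HL} is due to Heilmann and Lieb \cite{HL}.

\begin{lemma}\label{lem:two}
Let $b$ be black and $w$ white, and put $\bar m(v)=\xi\sum_{v'}[v,v']_0$. Then
\begin{gather}
[b,w]_\xi-[b]_\xi[w]_\xi=\sum_{\gamma:b\to w}\omega(\gamma)[\gamma]_\xi^2,\qquad\xi\sum_w\sum_{\gamma:b\to w}\omega(\gamma)[\gamma]_\xi^2\le[b]_\xi,\label{eq:HL}\\
[b]_\xi=\xi\sum_w\sum_{\gamma:b\to w}\omega(\gamma)[\gamma]_0[\gamma]_\xi,\label{eq:mixed}\\
\big|\xi\partial_\xi[b,w]_\xi\big|\le2[b]_\xi[w]_\xi.\label{eq:der}
\end{gather}
Moreover, for every $S$ and $v\in S$,
\begin{equation}\label{eq:Gauss}
[S]_\xi\le\sum_{v'\in S\setminus v}[v,v']_0\,[S\setminus\{v,v'\}]_\xi+\bar m(v)[S\setminus v]_\xi.
\end{equation}
\end{lemma}

\begin{proof}
Consider pairs $(\cM,\cM')$ of matchings of $\sG-\{b,w\}$ and $\sG$. Their total weight is $[b,w]_\xi$. Those in which a given path $\gamma:b\to w$ is a component have weight $\omega(\gamma)[\gamma]_\xi^2$. On the pairs in which $b$ and $w$ are not connected, we switch the component of $w$. This is a weight-preserving map to pairs of matchings of $\sG-b$ and $\sG-w$. It is a bijection, since in the latter pairs the path from $b$ enters white vertices through edges of $\cM'$ and so cannot reach $w$. This proves the identity in \eqref{eq:HL}.

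Next consider pairs of matchings of $\sG-b$ and $\sG$. Those in which the component of $b$ is a path $\gamma$ ending at a white vertex have weight $\xi\omega(\gamma)[\gamma]_\xi^2$. This gives the inequality in \eqref{eq:HL}. If the second matching is perfect, the component of $b$ always ends at a white monomer of the first, which gives \eqref{eq:mixed}.

The quantity $\xi\partial_\xi[b,w]_\xi$ is the weighted sum of $\#\cM-\#\cM'$ over the pairs in the first paragraph. A component containing neither $b$ nor $w$ contributes zero to this sum, because switching it reverses the sign of its contribution. A path from $b$ to $w$ contains no monomer. If $b$ and $w$ are not connected, which has weight $[b]_\xi[w]_\xi$, each of their components contains one monomer. This proves \eqref{eq:der}.

For \eqref{eq:Gauss}, superpose a matching of $\sG-S$ and a perfect matching of $\sG$. The path from $v$ ends at a vertex $v'$ that belongs to $S$ or is a monomer. Switching this path is injective and produces the first or the second term, respectively.
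\end{proof}

\subsection{Several matchings with a common center}

Let $\cM_0$ be a matching of $\sG$ with monomer weight $\xi$. We call it the \emph{center}. For $i=1,\dots,r$ let $\cM_i$ be a perfect matching of $\sG-\{b_i,w_i\}$, with $b_i$ black and $w_i$ white. We say that $\cM_i$ is \emph{linked} if the component of $b_i$ in $\cM_0\cup\cM_i$ is a path $\gamma_i$ ending at $w_i$. The edges of $\gamma_i$ going from black to white then belong to $\cM_0$, and the others to $\cM_i$. Hence, for pairwise disjoint paths, the tuples linked by $\gamma_1,\dots,\gamma_r$ have weight
\begin{equation}\label{eq:star}
[\gamma_1\cup\dots\cup\gamma_r]_\xi\prod_{i=1}^r\omega(\gamma_i)[\gamma_i]_0.
\end{equation}
The matchings are independent, so the event that two of the paths meet involves only three of them.

\begin{lemma}\label{lem:meet}
Let $r=2$. Let $I_\xi$ be the weight of the triples in which $\cM_1$ and $\cM_2$ are linked, $\gamma_1\cap\gamma_2\ne\emptyset$, $b_1\notin\gamma_2$ and $b_2\notin\gamma_1$. Then
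\begin{equation}\label{eq:meet}
I_\xi\le\sum_{b\ \mathrm{black}}\ \sum_{u_1,u_2}\omega_{u_1b}\,\omega_{u_2b}\,[b_1,b_2,u_1,u_2]_\xi\,[b,w_1]_0\,[b,w_2]_0.
\end{equation}
The bound remains true if, for one or both values of $i$, we apply $\xi\sum_{b_i}$ on the left and delete $b_i$ on the right.
\end{lemma}

\begin{proof}
Let $b$ be the first vertex of $\gamma_2$ that lies on $\gamma_1$. It is black, because a white vertex is preceded on both paths by its partner in $\cM_0$. It differs from $b_1$ and $b_2$. Let $u_i$ be its predecessor on $\gamma_i$, and let $\gamma_i^-$ be the part of $\gamma_i$ from $b_i$ to $u_i$. These two parts are disjoint.

Delete the edge $u_ib$ from $\cM_i$ and exchange the edges of $\cM_0$ and $\cM_i$ along $\gamma_i^-$, for $i=1,2$. The new center is a matching of $\sG-\{b_1,b_2,u_1,u_2\}$ with the same monomers as before. The new $\cM_i$ is a perfect matching of $\sG-\{b,w_i\}$. In the union of these two, the component of $u_i$ is $\gamma_i^-$. So the operation is injective for given $b,u_1,u_2$, and \eqref{eq:meet} follows.

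The inversion also recovers $b_i$, as the other end of $\gamma_i^-$. We may therefore sum over $b_i$ and count it as a monomer of the center. This gives the last claim.
\end{proof}

\section{The Gibbs state part I: approximation by matchings}\label{sec:approx}

In this section and the next, all parameters of the model, including $L$, are fixed. Constants may depend on them, and limits refer to an integer $n\to\infty$. Put
\[
\eta=\beta/n,\qquad K=\lceil1/(U\eta)\rceil,\qquad A=\delta-\eta k,\qquad\xi=h\eta/\sqrt K.
\]
For large $n$ we have $A\ge0$.

Over each point $(x,\tau)$ with $\tau\in\eta\mathbb Z/\beta\mathbb Z$ we place $K$ \emph{slots}. A slot consists of a black and a white vertex, joined by an edge of weight one. The white vertex of every slot over $(x,\tau)$ is joined to the black vertex of every slot over $(x',\tau+\eta)$ by a \emph{hopping edge} of weight $A(x'-x)/K$. This defines $\sG$. A slot is \emph{vacant} in a matching that contains its edge, and \emph{occupied} otherwise. We set
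\begin{equation}\label{eq:Gn}
G^{(n)}_h(X_1,\dots,X_r;Y_1,\dots,Y_s)=K^{-(r+s)/2}\sum[b_1,\dots,b_r,w_1,\dots,w_s]_\xi,
\end{equation}
where $b_i$ runs over the black vertices over $X_i$ and $w_j$ over the white vertices over $Y_j$.

\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item $Z_\xi(\emptyset)$ converges to $\Tr e^{-\beta H}$, locally uniformly in $h\in\mathbb C$. For fixed $r$, $s$ and $h\ge0$, the function \eqref{eq:Gn} is uniformly bounded. If the times converge to distinct limits, it converges to $G_h$, and its derivatives in $h$ converge too.
\item The matchings in which a prescribed slot is occupied contribute $O(1/K)$ to \eqref{eq:Gn}, uniformly in the slot and the points.
\end{enumerate}
\end{lemma}

\begin{proof}
An occupied slot carries one particle. The particle arrives along a hopping edge, or it is created there if the black vertex is uncovered. It leaves along a hopping edge, or it is annihilated if the white vertex is uncovered. Each of the two vertices carries a factor $K^{-1/2}$. If $N$ particles pass through a given point, summing over their slots therefore gives the factor
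\[
D(N)=\frac{K(K-1)\cdots(K-N+1)}{K^N}\le e^{-N(N-1)/(2K)}.
\]
Represent Fock space by polynomials, with $a_x^*=z_x$ and $a_x=\partial_{z_x}$. Let $\Gamma(A)$ be the substitution $z\mapsto A*z$, which moves all particles independently. Summing over the slots yields
\[
Z_\xi(\emptyset)=\Tr\Big[\Gamma(A)\,e^{h\eta\sum_xa_x}\prod_xD(n_x)\,e^{h\eta\sum_xa_x^*}\Big]^n.
\]
The numerator of \eqref{eq:Gn} is obtained by inserting an operator $a_x^*$ for each $X_i$ and an operator $a_x$ for each $Y_j$ next to the corresponding exponential.

Let first $h=0$. On the finite-dimensional $N$-particle sector, $\Gamma(A)\prod_xD(n_x)=1-\eta H+o(\eta)$, and the norm of this operator is at most $\exp(\eta(CN-cN^2))$. The insertions change the particle number by at most $r+s$ and grow polynomially in $N$, as does the dimension of the sector. Boundedness and convergence follow by dominated convergence in $N$.

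For general $h$ we expand in powers of $h$. The coefficient of $h^j$ is $1/j!$ times a Riemann sum of zero-field functions with $j$ further points. It converges to the corresponding coefficient of the Dyson series. By \eqref{eq:Gauss}, a zero-field function with $2l$ points is at most $l!\,C^l$. This dominates the series on every disc and proves (a).

For (b), permutation symmetry of the slots shows that the contribution is $1/K$ times the weighted number of occupied slots over the point in question. The black vertex of such a slot is one of the $b_i$, or a monomer, or covered by a hopping edge. So this number is bounded by functions \eqref{eq:Gn} with at most two more points.
\end{proof}

We use the following rules to pass to the limit. By permutation symmetry, summing $[b,w]_0$ over the slots of \emph{one} of its two arguments already gives $G^{(n)}(X;Y)$. In particular $\bar m(v)$ does not depend on $v$, and
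\begin{equation}\label{eq:mbar}
\bar m=(1+o(1))\,\chi h/\sqrt K,\qquad[v]_\xi=(1+o(1))\,m/\sqrt K.
\end{equation}
The edges at a vertex have total weight $2+O(\eta)$, of which $1+O(\eta)$ is carried by hopping edges. All but $O(\eta)$ of this weight leads to the same site, at the same or an adjacent time. Finally, since $(K\eta)^{-1}\to U$, the operation $K^{-2}\sum_{b\ \mathrm{black}}$ is a Riemann sum for $U\int\de Z$. Lemma~\ref{lem:approx}(a) justifies dominated convergence in all these sums.

\section{The Gibbs state part II: correlation inequalities}\label{sec:ineq}

\subsection{Proof of parts (a), (b), (d) and (e) of Theorem~\ref{thm:ineq}}

\textbf{Part (a).} The bound $\mathcal U\ge0$ is the limit of \eqref{eq:Gauss} with $\xi=0$. For the other bound, superposition with a perfect matching of $\sG$ gives
\[
[b_1,b_2,w_1,w_2]_0=\sum\omega(\gamma_1)\omega(\gamma_2)[\gamma_1\cup\gamma_2]_0^2,
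\]
where the sum runs over disjoint paths that join $b_1,b_2$ to $w_1,w_2$ in either order. Consider the order $\gamma_i:b_i\to w_i$, and use
\[
[\gamma_1\cup\gamma_2]_0^2\ge2[\gamma_1\cup\gamma_2]_0[\gamma_1]_0[\gamma_2]_0-[\gamma_1]_0^2[\gamma_2]_0^2.
\]
For $\xi=0$ all matchings are linked. By \eqref{eq:star} and \eqref{eq:HL}, this order therefore contributes at least $[b_1,w_1]_0[b_2,w_2]_0-2I'$, where $I'$ is the weight of the triples with $\gamma_1\cap\gamma_2\ne\emptyset$.

Now sum over the slots as in \eqref{eq:Gn}. If $b_2\in\gamma_1$, the slot of $b_2$ is occupied in $\cM_0$ or $\cM_1$. This contributes $O(1/K)$ by Lemma~\ref{lem:approx}(b), and so does the case $b_1\in\gamma_2$. The rest of $I'$ is $I_0$. We apply \eqref{eq:meet} and then \eqref{eq:Gauss}. The two pairings and the sums over $u_1$ and $u_2$ each give a factor two. In the limit $I'$ is thus at most
\[
8U\int G(X_1;Z)G(X_2;Z)G(Z;Y_1)G(Z;Y_2)\de Z.
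\]
Adding the two orders proves (a).

\medskip\noindent\textbf{Part (b).} The Heilmann--Lieb theorem \cite{HL} states that for nonnegative edge weights the polynomial $\xi\mapsto Z_\xi(\emptyset)$ has only purely imaginary zeros. The first claim follows by Hurwitz's theorem. We also have $Z_\xi(\emptyset)=Z_0(\emptyset)\prod_j(1+\lambda_jh^2)$ with $\lambda_j\ge0$, so that
\[
\beta Vm=\lim_{n\to\infty}\sum_j\frac{\lambda_jh}{1+\lambda_jh^2}.
\]
Hence $m/h$ is nonincreasing. Comparing the coefficients of $h^2$ and $h^4$ in the logarithm gives $\sum_j\lambda_j\to\beta V\chi$ and $\sum_j\lambda_j^2\to\frac12\int\mathcal U$, with all four points integrated. By (a) the latter is at most $16U\beta V\chi^4$. The bounds on $m$ follow from $1-u\le(1+u)^{-1}\le1$.

\medskip\noindent\textbf{Parts (d) and (e).} The limit of \eqref{eq:der} is $|h\partial_hG_h(X;Y)|\le2m^2$. Letting the two points merge gives $|h\partial_h\varrho|\le2m^2$. Since $\partial_h\varrho=2\partial_\mu m$, this is (d). Part (e) is the limit of \eqref{eq:HL}. \qed

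\subsection{Proof of part (c) of Theorem~\ref{thm:ineq}}

\textbf{Step 1: reduction to four paths.} Superpose a perfect matching of $\sG-\{b,w\}$ and a matching of $\sG$ with monomer weight $\xi$. Either $b$ is connected to $w$, or their components are disjoint paths $\gamma^\bullet$ and $\gamma^\circ$ that end at a black and a white monomer, respectively. We multiply by $\xi^2$, sum over $b$ and $w$, and use \eqref{eq:mixed}. The result is
\begin{equation}\label{eq:defect}
\xi^2\sum_{b,w}[b,w]_0-\xi\sum_b[b]_\xi=\xi^4\sum_{\gamma^\bullet,\gamma^\circ}\omega(\gamma^\bullet)\omega(\gamma^\circ)[\gamma^\bullet\cup\gamma^\circ]_0[\gamma^\bullet\cup\gamma^\circ]_\xi.
\end{equation}
The paths are directed and disjoint, $\gamma^\bullet$ has two black ends, and $\gamma^\circ$ has two white ends. The left side converges to $\beta Vh(\chi h-m)$.

Fix a slot over a point $W$, with vertices $b^*$ and $w^*$. Let $\ell(w)$ and $\ell(b)$ be the weights of the hopping edges $wb^*$ and $w^*b$, or zero if there is no such edge. We give a pair of endpoints $(b_i,w_i)$ the weight
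\begin{equation}\label{eq:ends}
\xi\,\ell(w_i)\quad\text{for }i=1,2,\qquad\qquad\xi\,\ell(b_i)\quad\text{for }i=3,4.
\end{equation}
Let $\pi$ be the product measure on quadruples of paths $\gamma_i:b_i\to w_i$ in which $\gamma_i$ has the weight \eqref{eq:ends} times $\omega(\gamma_i)[\gamma_i]_0^2$. By \eqref{eq:HL} and \eqref{eq:mbar}, its mass is
\[
|\pi|=\big(\bar m\hat A(0)\big)^4=(1+o(1))(\chi h)^4K^{-2}.
\]
We write $\mathbb E$ for the expectation in $\pi/|\pi|$. It does not depend on $\xi$.

Call a quadruple \emph{admissible} if its paths are pairwise disjoint, avoid $b^*$ and $w^*$, and no slot has its two vertices on different paths. With $\Gamma=\gamma_1\cup\dots\cup\gamma_4$, define on the support of $\pi$
\[
f_{\xi'}=\mathbf 1_{\mathrm{admissible}}\,\frac{[\Gamma\cup\{b^*,w^*\}]_{\xi'}}{\prod_i[\gamma_i]_0},\qquad\xi'\in\{0,\xi\}.
\]
An admissible quadruple gives a term of \eqref{eq:defect}: join $\gamma_1$ to $\gamma_2$ through $b^*$, and $\gamma_3$ to $\gamma_4$ through $w^*$. The chosen slot is then the only one with a vertex on each of $\gamma^\bullet$ and $\gamma^\circ$, so no term is obtained twice. There are $VnK$ slots, all equivalent by symmetry. Therefore
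\begin{equation}\label{eq:reduce}
\chi h-m\ge U\chi^4h^3\liminf_{n\to\infty}\mathbb E[f_0f_\xi].
\end{equation}

\medskip\noindent\textbf{Step 2: second moments.} The edge $b^*w^*$ has weight one, so $[\Gamma\cup\{b^*,w^*\}]_\xi\le[\Gamma]_\xi$. Consider pairs of matchings of $\sG-\{w_1,w_2\}$ and $\sG-\{b_3,b_4\}$. Those in which the components of $w_1,w_2,b_3,b_4$ are $\gamma_1,\dots,\gamma_4$ have weight $\xi^4[\Gamma]_\xi^2\prod_i\omega(\gamma_i)$. Hence
\[
\int f_\xi^2\de\pi\le\sum\ell(w_1)\ell(w_2)\ell(b_3)\ell(b_4)\,[w_1,w_2]_\xi[b_3,b_4]_\xi\le|\pi|,
\]
because \eqref{eq:Gauss} bounds each bracket by $\bar m^2$. Thus $\mathbb E[f_\xi^2]\le1$. Letting $\xi\to0$ at fixed $n$ gives $\mathbb E[f_0^2]\le1$.

\medskip\noindent\textbf{Step 3: first moments.} Choose independently a center $\cM_0$ with monomer weight $\xi$, and matchings $\cM_1,\dots,\cM_4$ whose endpoints are weighted by \eqref{eq:ends}. By \eqref{eq:star}, $\mathbb E[f_\xi]$ is the probability that all four are linked, that the quadruple is admissible, and that the chosen slot is vacant in $\cM_0$. We estimate the ways in which this can fail.

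First we discard three events:
\begin{itemize}
\item the chosen slot is occupied in one of the five matchings;
\item an endpoint $b_i$ or $w_i$ lies in a slot occupied in a matching other than $\cM_i$;
\item some slot is occupied in three of the matchings.
\end{itemize}
By independence and Lemma~\ref{lem:approx}(b), their probability is $O(K^{-1})+O(nK\cdot K^{-3})=o(1)$. Outside the first event the paths avoid $b^*$ and $w^*$. A slot with its vertices on two disjoint paths $\gamma_i$ and $\gamma_j$ is occupied in $\cM_0$, $\cM_i$ and $\cM_j$. So it remains to treat unlinked matchings and intersections.

By \eqref{eq:mixed}, a given $\cM_i$ is linked with probability $[v]_\xi/\bar m\to m/(\chi h)$. By part (b) this limit is at least $1-16U\chi^3h^2$.

For the pair $\gamma_1,\gamma_2$ we apply Lemma~\ref{lem:meet} with both black ends summed, and use $[u_1,u_2]_\xi\le\bar m^2$. After division by the mass $(\bar m\hat A(0))^2$, the probability of an intersection is in the limit at most
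\[
4U\int G(Z;W)^2\de Z=4UB.
\]
The pair $\gamma_3,\gamma_4$ obeys the same bound, with the colors exchanged.

For each of the four mixed pairs, say $\gamma_1,\gamma_3$, we apply the lemma with $b_1$ summed. By \eqref{eq:Gauss},
\[
[b_3,u_1,u_2]_\xi\le\big([b_3,u_1]_0+[b_3,u_2]_0\big)\bar m+\bar m^3,
\]
and the sum over $w_3$ gives another factor $\bar m$. In the limit the probability is at most
\[
4U\int\big(2G(W;Z)+\chi^2h^2\big)G(Z;W)\de Z\le8UB+4U\chi^3h^2.
\]
Altogether $\liminf_n\mathbb E[f_\xi]\ge1-\epsilon$, where $\epsilon=80U(B+\chi^3h^2)$. The same holds for $f_0$. In that case all matchings are linked, and the intersection bounds follow by letting $\xi\to0$ at fixed $n$ in the normalized estimates.

\medskip\noindent\textbf{Step 4: conclusion.} Steps 2 and 3 give $\mathbb E[(f_{\xi'}-1)^2]\le2\epsilon+o(1)$ for both values of $\xi'$. By the Cauchy--Schwarz inequality,
\[
\mathbb E[f_0f_\xi]=\mathbb E[f_0]+\mathbb E[f_\xi]-1+\mathbb E[(f_0-1)(f_\xi-1)]\ge1-4\epsilon-o(1).
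\]
Inserting this into \eqref{eq:reduce} proves (c). \qed

\section{The Gibbs state part III: a bound for the bubble diagram}\label{sec:bubble}

From now on $U\le1$, $|\mu|\le6$ and $\hat t(0)\le2$. The constants are again uniform in $U$, $\mu$, $h$ and $L$, and they are uniform in $t$. We put $\eps_t(p)=\hat t(0)-\hat t(p)$.

\subsection{Preparations}

For $0<\tau<\beta$ let $\varphi_p(\tau)$ be the Fourier transform of $x\mapsto G_h((0,0);(x,\tau))-m^2$, extended continuously to $[0,\beta]$. With $\tilde a_p=\hat a_p-\langle\hat a_p\rangle$ we have
\[
\varphi_p(\tau)=\langle e^{\tau H}\tilde a_pe^{-\tau H}\tilde a_p^*\rangle,\qquad\varphi_p(\beta)=\langle\tilde a_p^*\tilde a_p\rangle.
\]
By the spectral theorem this function is nonnegative and convex. At $h=0$ its integral is $\hat g(p)$, so $0\le\hat g(p)\le\chi$. An \emph{averaging kernel} is an even function $q\ge0$ with $\hat q\ge0$ and $\hat q(0)=1$.

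\begin{lemma}\label{lem:prep}
\begin{enumerate}
\item $m^2\le\varrho\le C/U+h^2$.
\item $\varphi_p(\tau)\le\beta^{-1}\int_0^\beta\varphi_p+C(1+Uh^2)$. In particular, $B\le C(1+(g*g)(0))$.
\item At $h=0$ we have $\hat k(0)\le1/\chi\le\hat k(0)+2U\varrho$ and $g\ge ct$. If $\hat k(0)>0$, then $g$ is bounded pointwise by the convolution inverse of $k$.
\item Let $h=0$ and replace $t$ by $t+sq$, with an averaging kernel $q$ on $\Lambda$. Then
\[
\partial_sg=g*q*g-E,\qquad0\le E\le CUq(0)\chi^2\,g*g.
\]
Moreover,
\begin{equation}\label{eq:ODE}
(1-32UB)\,g*g\le\partial_\mu g\le g*g.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The vacuum gives $P\ge0$. From $h(a_x+a_x^*)\le n_x+h^2$ we get $H\ge\sum_x(\frac U2n_x^2-Cn_x-h^2)$, and hence $P\le C/U+h^2$. By convexity, $\varrho\le P(\mu+1)-P(\mu)$.

(b) We have $\varphi_p(0)-\varphi_p(\beta)=1$ and
\[
\varphi_p'(\beta)-\varphi_p'(0)=\langle[\hat a_p^*,[H,\hat a_p]]\rangle=\hat k(p)+2U\varrho.
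\]
Convexity and (a) imply $|\varphi_p'|\le C(1+Uh^2)$. This proves the first claim, and the second follows by Plancherel's identity.

(c) Integrating the equation of motion over $0<\tau<\beta$ gives $k*g=\delta-U\Pi$, where
\[
\Pi(x)=\int_0^\beta\langle e^{\tau H}a_x^*a_xa_xe^{-\tau H}a_0^*\rangle\de\tau.
\]
Positivity and $\mathcal U\ge0$ give $0\le\Pi\le2\varrho g$. Summing over $x$ yields the bounds on $1/\chi$, for all $\mu\in\mathbb R$. We also obtain $(1-\mu+2U\varrho)g\ge\delta+t*g$, and hence $g\ge ct$. If $\hat k(0)>0$, the inverse of $k$ is nonnegative, and we apply it to $k*g\le\delta$.

(d) The derivative of $G(X;Y)$ in $s$ is the truncated correlation with $\int\de\tau\sum_{z,z'}q(z-z')a_z^*a_{z'}$. With $W=(z,\tau)$ and $W'=(z',\tau)$ it equals
\[
\int_0^\beta\de\tau\sum_{z,z'}q(z-z')\big[G(X;W')G(W;Y)-\mathcal U(X,W;Y,W')\big].
\]
We integrate over the time of $Y$ and use Theorem~\ref{thm:ineq}(a). This gives
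\[
0\le E\le32U\Big(\frac1V\sum_p\hat q(p)\int_0^\beta\varphi_p(\tau)\varphi_p(\beta-\tau)\de\tau\Big)\,g*g.
\]
By (b), and since $\chi\ge c$ by (c), the expression in parentheses is at most $Cq(0)\chi^2$. For $q=\delta$ it is at most $B$, which gives \eqref{eq:ODE}.
\end{proof}

\subsection{The bubble condition}

\begin{proposition}\label{prop:bubble}
Let $\sigma\in(0,1)$ and $A_0>0$. There are $U_0$ and $C$, depending only on $\beta$, $\sigma$ and $A_0$, with the following property. Assume $U\le U_0$, $\hat t(0)\le1$, $0<\lambda\le1$ and
\begin{equation}\label{eq:Afinite}
\frac1V\sum_{p\in\Lambda^*}(\eps_t(p)+\lambda)^{-2-\sigma}\le A_0.
\end{equation}
Then there is $\mu_\lambda\in[-1,5]$ with $\chi(\mu_\lambda)=1/\lambda$, and on $[-1,\mu_\lambda]$ we have
\[
B\le C,\qquad1-CU\le-\partial_\mu(1/\chi)\le1.
\]
\end{proposition}

\begin{proof}
At $\mu=-1$ we have $1\le\hat k(0)\le2$. Lemma~\ref{lem:prep} gives first $\chi\le1$, then $\varrho=V^{-1}\sum_p\varphi_p(\beta)\le C$ and $B\le C$, and finally
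\begin{equation}\label{eq:start}
\hat k(0)\le1/\chi(-1)\le\hat k(0)+CU\le3.
\end{equation}
Put $\vartheta=\sigma/40$. Let $[-1,\mu']$ be the largest interval in $[-1,6]$ starting at $-1$ on which $\chi\le1/\lambda$ and $32UB\le\vartheta$. There \eqref{eq:ODE} gives $(1-\vartheta)\chi^2\le\partial_\mu\chi\le\chi^2$. So $\mu'\le5$, and we can use $u=\ln\chi$ as the variable. We show that $B\le C$ on this interval, with $C$ independent of $U$.

We first locate the momenta at which $\hat g$ is comparable to $\chi$. Let $z=1-\hat g(p)/\chi\in[0,1]$. Multiplying \eqref{eq:ODE} by $1-\cos p\cdot x$ and summing over $x$ gives $\partial_\mu(\chi z)\ge(1-\vartheta)\chi^2z(2-z)$. Therefore
\[
\partial_uz\ge z(a-z),\qquad a=1-2\vartheta.
\]
At $\mu=-1$ we have $z\ge c\eps_t(p)$, since $g\ge ct$. Solving the differential inequality gives
\[
\frac1z\le\frac1a+\frac C{\eps_t(p)\chi^a}.
\]
Hence $\hat g(p)>3\vartheta\chi$ implies $\eps_t(p)\le C\chi^{-a}$. We also have $\lambda\le\chi^{-1}\le3\chi^{-a}$. By \eqref{eq:Afinite}, the fraction of momenta with $\hat g(p)>3\vartheta\chi$ is thus at most
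\begin{equation}\label{eq:fraction}
C\chi^{-a(2+\sigma)}\le C\chi^{-2-\sigma/2}.
\end{equation}

Let $S_j=g^{*j}(0)=V^{-1}\sum_p\hat g(p)^j$. At $\mu=-1$ these numbers are at most one. Since $g\ge0$, the upper bound in \eqref{eq:ODE} gives $\partial_\mu S_j\le jS_{j+1}$, and so $\partial_uS_j\le2jS_{j+1}/\chi$. From \eqref{eq:fraction} we get $S_4\le3\vartheta\chi S_3+C\chi^{2-\sigma/2}$. It follows that
\[
\partial_uS_3\le18\vartheta S_3+C\chi^{1-\sigma/2}.
\]
As $18\vartheta<1-\sigma/2$, this implies $S_3\le C\chi^{1-\sigma/2}$. Then $\partial_uS_2\le Ce^{-\sigma u/2}$, so $S_2\le C$, and $B\le C$ by Lemma~\ref{lem:prep}(b).

For small $U$ we conclude that $32UB\le\vartheta/2$ on $[-1,\mu']$. By continuity the interval can only end because $\chi(\mu')=1/\lambda$. The bound on the derivative follows from \eqref{eq:ODE}.
\end{proof}

\section{The susceptibility and the critical isotherm}\label{sec:exp}

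In this section $t$ is the periodization of $J$. By (A) and the convergence of Riemann sums, there is $A_0$ such that \eqref{eq:Afinite} holds for every $\lambda>0$ and all $L$ large enough, depending on $\lambda$.

\subsection{Proof of part (a) of Theorem~\ref{thm:main}}

By Theorem~\ref{thm:ineq}(d), the functions $1/\chi$, $h/m_\infty$ and $1/\chi_\infty$ are $1$-Lipschitz in $\mu$. Take any sequence $L\to\infty$ along which $1/\chi$ converges uniformly on $[-1,6]$, and call the limit $\psi$. Proposition~\ref{prop:bubble}, applied for every $\lambda$, shows that $\psi$ has a first zero $\mu'$, and that
\begin{equation}\label{eq:psi}
(1-CU)(\mu'-\mu)\le\psi(\mu)\le\mu'-\mu,\qquad-1\le\mu\le\mu'.
\end{equation}
Theorem~\ref{thm:ineq}(b) gives $1/\chi_\infty=\psi$ on $[-1,\mu')$, and by continuity also at $\mu'$. For $\mu<-1$ we have $1/\chi_\infty\ge-\mu$ by Theorem~\ref{thm:ineq}(b) and Lemma~\ref{lem:prep}(c). Hence $\mu'=\muc$, and \eqref{eq:psi} proves (a). Together with \eqref{eq:start} it also gives $0\le\muc\le CU$.

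The sequence was arbitrary. So $1/\chi\to1/\chi_\infty$ on $[-1,\muc]$, and $\limsup_{L\to\infty}B\le C$ for $-1\le\mu<\muc$. \qed

\subsection{Proof of part (b) of Theorem~\ref{thm:main}}

Fix $h$ with $0<y\le1/10$ and put $F(\mu)=h/m_\infty(\mu,h)$. Choose $\mu_1\in[-1,\muc)$ with $1/\chi_\infty(\mu_1)=10y$. At this point $U\chi_\infty^3h^2=10^{-3}$. For small $U$, the square bracket in Theorem~\ref{thm:ineq}(c) is then at least $1/2$ in the limit $L\to\infty$. Parts (b) and (c) of that theorem give
\[
10y+\frac y{200}\le F(\mu_1)\le20y.
\]
By (a), again for small $U$, we have $\muc-\mu_1\le10y+y/800$.

Since $F$ is $1$-Lipschitz, $F(\mu)\le31y+|\theta|$ for all $\mu$. In view of \eqref{eq:mL}, this is the lower bound on $m_\infty$ for $\theta\le y$.

The Lipschitz bound also gives $F(\mu)\ge y/400$ for $\mu_1\le\mu\le\muc+y/800$. For $-1\le\mu\le\muc$ we have $F(\mu)\ge1/\chi_\infty(\mu)\ge|\theta|/2$, and $|\theta|\ge10y$ if $\mu\le\mu_1$. Thus
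\begin{equation}\label{eq:upper}
m_\infty\le\frac{Ch}{|\theta|+y}\qquad\text{if }\theta\le y/800.
\end{equation}
If $y/800<\theta\le c$, we increase the field until $y=800\,\theta$. This can only increase $m_\infty$. Since $h=y^{3/2}U^{-1/2}$, the bound \eqref{eq:upper} then gives $m_\infty\le C\sqrt{\theta/U}$. By \eqref{eq:mL} we have $m_\infty\le C\mL$ in both cases. \qed

\section{The condensate}\label{sec:cond}

\subsection{Adding a spread-out hopping}

Let $\hat t(0)\le1$, let $q$ be an averaging kernel on $\Lambda$, and let $0<a\le1$. For $0\le s\le a$ we denote by $P(s,h)$ and $m(s,h)$ the pressure and the order parameter with hopping $t+sq$, at fixed $\mu$. For $0<h\le U^{-1/2}$ we put
\[
\mathcal E(h)=q(0)\ln\frac2{h\sqrt U}.
\]

\begin{lemma}\label{lem:HJ}
\begin{enumerate}
\item For all $h,z\ge0$ we have $P(a,h)\ge P(0,h+az)-az^2$.
\item For $0<h\le U^{-1/2}$ there is $z\in[0,CU^{-1/2}]$ with $P(a,h)\le P(0,h+az)-az^2+C\mathcal E(h)$.
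\item If $m(0,aM)\ge M>0$ and $0<h\le U^{-1/2}$, then $m(a,2h)\ge M-C\mathcal E(h)/h$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial_hP=2m$ and $\partial_sP=m^2+V^{-1}\sum_p\hat q(p)\varphi_p(\beta)$. Theorem~\ref{thm:ineq}(e) gives $\int_0^\beta\varphi_p\le m/h$. With Lemma~\ref{lem:prep}(b) we obtain
\begin{equation}\label{eq:HJ}
0\le\partial_sP-m^2\le Cq(0)\,(1+Uh^2+m/h).
\end{equation}
The derivative of $s\mapsto P(s,h+(a-s)z)$ is therefore at least $m^2-2mz\ge-z^2$. This proves (a).

For (b), solve $h'(s)=-m(s,h(s))$ backwards from $h(a)=h$. By Lemma~\ref{lem:prep}(a) and Gr\"onwall's inequality, $h(s)$ and $m(s,h(s))$ are at most $CU^{-1/2}$. Let $z=a^{-1}\int_0^am\de s$, so that $h(0)=h+az$. Integrating \eqref{eq:HJ} along the solution gives
\[
P(a,h)-P(0,h+az)\le-\int_0^am^2\de s+Cq(0)\Big(a+\ln\frac{h(0)}h\Big).
\]
Since $\int_0^am^2\de s\ge az^2$, part (b) follows.

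For (c), the monotonicity of $m/h$ gives $m(0,az)\ge z$ for $0\le z\le M$. Hence $z\mapsto P(0,h+az)-az^2$ increases on $[0,M]$, and the inequality in (b) holds with some $z\ge M$. We apply (a) with this $z$ and the field $2h$. By convexity in the field,
\[
2h\,m(a,2h)\ge P(a,2h)-P(a,h)\ge P(0,2h+az)-P(0,h+az)-C\mathcal E(h)\ge2hM-C\mathcal E(h).\qedhere
\]
\end{proof}

\subsection{Proof of part (c) of Theorem~\ref{thm:main}}

The bound on $m_*$ follows from (a) and (b) by letting $h\to0$. The bound on $N_0$ in terms of $m_*$ goes back to \cite{LSY,Su}, and we include a short proof. For $\mu<0$ the pressure is bounded by that of the ideal gas, and $\chi\le1/|\mu|$. The proof of Lemma~\ref{lem:prep}(b) then shows that $N_0$ is bounded, so we may assume $\mu\ge0$.

Let $t$ be the periodization of $J$ and let $q=1/V$. Then $\partial_sP(0,0)=N_0/V$. Convexity in $s$ and Lemma~\ref{lem:HJ}(b) give
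\[
a\,\frac{N_0}V\le P(a,h)-P(0,0)\le\sup_{0\le z\le CU^{-1/2}}\big[P(0,h+az)-P(0,0)-az^2\big]+C\mathcal E(h).
\]
We divide by $a$ and let $L\to\infty$, $h\to0$ and $a\to0$, in this order. The right side tends to at most $\sup_z(2m_*z-z^2)=m_*^2$. \qed

\subsection{Proof of parts (a) and (b) of Theorem~\ref{thm:BEC}}

\textbf{Step 1: decomposition of the tail.} Let $\kappa_*\in(0,1)$. For $0<r\le\kappa_*$ put $R(r)=(\kappa_*/r)^{1/\alpha}$, and let $q_r$ be the probability distribution on $\mathbb Z^d$ proportional to $\prod_{i=1}^d(1-|x_i|/R(r))_+$. It is positive definite and depends continuously on $r$. It is supported in $|x|_\infty<R(r)$ and bounded by $CR(r)^{-d}$. For $0<\kappa\le\kappa_*$ define
\[
T_\kappa=\sum_{j\ge1}\kappa_j\,q_{\kappa_j},\qquad\kappa_j=2^{-j}\kappa.
\]
Then $\sum_xT_\kappa(x)=\kappa$. Summing a geometric series gives $T_\kappa(x)\le C\kappa_*(1+|x|)^{-d-\alpha}$, with $C$ depending only on $d$ and $\alpha$. By (B) we can fix $\kappa_*$, depending only on $J$, such that $J-T_\kappa\ge0$.

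We now periodize all kernels and keep their names. Each $q_r$ becomes an averaging kernel with
\begin{equation}\label{eq:q}
\max_xq_r(x)\le C(r^{d/\alpha}+V^{-1}).
\end{equation}
A superscript $\kappa$ refers to the system \eqref{eq:k} with $t=J-T_\kappa$. For this system $\hat k(0)=\kappa-\mu$.

\medskip\noindent\textbf{Step 2: the initial scale.} Assume that $U$ is so small that $\muc\le\kappa_*/4$, and fix $\mu$ with $0<\theta\le\kappa_*/4$. We claim that for large $L$ there is $\kappa$ with
\begin{equation}\label{eq:kappa}
\theta/2\le\kappa\le\kappa_*,\qquad\chi^\kappa(\mu)=4/\kappa.
\end{equation}
For $t=J-T_\kappa$ we have $\eps_t\ge\max(\eps-\kappa,0)$, and hence $\eps_t+\kappa/4\ge(\eps+\kappa)/8$. So Proposition~\ref{prop:bubble} applies with $\lambda=\kappa/4$ and a constant $A_0$ depending only on $J$, for all $\kappa\in[\theta/2,\kappa_*]$ and large $L$. Let $\mu(\kappa)$ be the chemical potential it provides. This is the first solution of $1/\chi^\kappa=\kappa/4$. The derivative of $1/\chi^\kappa$ is at most $-1/2$ up to and including this point, so $\mu(\kappa)$ is continuous in $\kappa$.

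Lemma~\ref{lem:prep}(d) implies $1/\chi^\kappa\le1/\chi+\kappa$. Since $1/\chi(\muc)\to0$, it follows that $\mu(\kappa)\le\muc+2\kappa$ for large $L$. In particular $\mu(\theta/2)\le\mu$. On the other hand, Lemma~\ref{lem:prep}(c) gives $\mu(\kappa_*)\ge3\kappa_*/4\ge\mu$. The intermediate value theorem proves \eqref{eq:kappa}.

Put $M_0=\sqrt{\kappa/(512U)}$. By \eqref{eq:kappa} and Theorem~\ref{thm:ineq}(b),
\begin{equation}\label{eq:base}
m^\kappa(\kappa M_0/2)\ge2M_0(1-256UM_0^2/\kappa)=M_0,
\end{equation}
where the argument of $m^\kappa$ is the field.

\medskip\noindent\textbf{Step 3: induction over scales.} Let $j_*\ge0$ be the smallest integer with $R(\kappa_{j_*+1})\ge L$. We construct numbers $M_j\in[M_0/2,M_0]$ such that
\begin{equation}\label{eq:ind}
m^{\kappa_j}(\kappa_{j+1}M_j)\ge M_j,\qquad0\le j\le j_*.
\end{equation}
For $j=0$ this is \eqref{eq:base}. Assume it for some $j<j_*$. We apply Lemma~\ref{lem:HJ}(c) with
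\[
t=J-T_{\kappa_j},\qquad q=q_{\kappa_{j+1}},\qquad a=\kappa_{j+1},\qquad2h=\kappa_{j+2}M_0/2.
\]
Then $t+aq=J-T_{\kappa_{j+1}}$. Since $R(\kappa_{j+1})<L$, we have $q(0)\le C\kappa_j^{d/\alpha}$. Also $c\kappa_j^{3/2}\le h\sqrt U\le1$. The lemma gives $m^{\kappa_{j+1}}(2h)\ge M_{j+1}$ with a number $M_{j+1}\le M_j$ satisfying
\[
\frac{M_j-M_{j+1}}{M_0}\le\frac{C\kappa_j^{d/\alpha}\ln(2/\kappa_j)}{\kappa_jM_0^2}\le CU\kappa_j^{d/\alpha-2}\ln(2/\kappa_j).
\]
Because $d>2\alpha$, the sum of the right side over all $j$ is at most $CU$. For small $U$ we get $M_{j+1}\ge M_0/2$. Then $2h\le\kappa_{j+2}M_{j+1}$, and monotonicity in the field gives \eqref{eq:ind} for $j+1$.

\medskip\noindent\textbf{Step 4: the last scale.} Take $a=\kappa_{j_*}$, $M=M_{j_*}$, $t=J-T_a$ and $q=T_a/a$. Then $t+aq=J$. The kernel $q$ is a mixture of kernels $q_r$ with $R(r)\ge L$, so $q\le C/V$ by \eqref{eq:q}.

By \eqref{eq:ind} and the monotonicity of $m/h$, we have $m(0,h)\ge2h/a$ for $h\le aM/2$. Hence $P(0,aM/2)-P(0,0)\ge aM^2/2$. Convexity in $s$ and Lemma~\ref{lem:HJ}(a) with $z=M/2$ now give
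\[
\frac{M^2}4\le\frac{P(a,0)-P(0,0)}a\le\partial_sP(a,0)=\sum_xq(x)\langle a_0^*a_x\rangle\le\frac CV\sum_x\langle a_0^*a_x\rangle=C\,\frac{N_0}V.
\]
The expectations are those of the original model at $h=0$, and we used that they are nonnegative. Since $M^2\ge M_0^2/4\ge c\,\theta/U$, this is the lower bound in (a). The upper bounds are Theorem~\ref{thm:main}(c).

For (b), only the lower bound for $\theta\ge y$ remains. It follows from $m_\infty\ge m_*\ge c\sqrt{\theta/U}$ and \eqref{eq:mL}. \qed

\section{The correlation length}\label{sec:length}

We prove part (c) of Theorem~\ref{thm:BEC}. Fix $-1\le\mu<\muc$, let $h=0$, and now put $\kappa_j=2^{-j}\kappa_*$. For $0\le r\le\kappa_*$ let $t_r$ be the piecewise linear interpolation of $t_{\kappa_j}=J-T_{\kappa_j}$, with $t_0=J$. We denote the corresponding quantities by $g_r$ and $\chi_r$, and a dot stands for $-\partial_r$. On $(\kappa_{j+1},\kappa_j)$ we have $\dot t_r=q_{\kappa_{j+1}}$, which we abbreviate by $q$. By Lemma~\ref{lem:prep}(d) and \eqref{eq:q},
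\begin{equation}\label{eq:flow}
\dot g_r=g_r*q*g_r-E,\qquad0\le E\le e_r\,g_r*g_r,\qquad e_r=CU(r^{d/\alpha}+V^{-1})\chi_r^2.
\end{equation}
For large $L$ we know from Section~\ref{sec:exp} that $\chi_0\asymp(\muc-\mu)^{-1}$.

We first claim that, for small $U$ and large $L$,
\begin{equation}\label{eq:chir}
1/\chi_r\ge1/\chi_0+r/2,\qquad0\le r\le\kappa_*.
\end{equation}
Indeed, wherever this holds we have $e_r\le CUr^{d/\alpha-2}+C\chi_0^2/V\le1/4$, and \eqref{eq:flow} gives $\partial_r(1/\chi_r)\ge3/4$. So \eqref{eq:chir} propagates from $r=0$ by continuity. Since $d>2\alpha$, it implies for large $L$ that
\begin{equation}\label{eq:integrals}
\int_0^{\kappa_*}e_r\chi_r\de r\le1,\qquad\int_0^{\kappa_*}\chi_r^2\de r\le2\chi_0.
\end{equation}

Put $z=1-\hat g_r(p)/\chi_r$ and $v=z/\chi_r$. Summing \eqref{eq:flow} against $1$ and against $1-\cos p\cdot x$ gives
\begin{equation}\label{eq:v}
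\dot v=(1-\hat q(p))(1-z)^2-z\chi_rv+O(e_r\chi_rv).
\end{equation}
At $r=\kappa_*$ we have $\kappa_*/2\le\hat k(0)\le2$. Both pointwise bounds of Lemma~\ref{lem:prep}(c) apply there, and they give $v\asymp\eps_{t_{\kappa_*}}(p)$. Moreover,
\[
\eps_{t_{\kappa_*}}(p)+\int_0^{\kappa_*}(1-\hat q(p))\de r=\eps(p).
\]
By \eqref{eq:v}, \eqref{eq:integrals} and Gr\"onwall's inequality, $v\le C\eps(p)$ for all $r$.

Now let $\eps(p)\le c/\chi_0$ with a small constant $c$. Then $z\le C\chi_r\eps(p)\le1/2$, and $\int_0^{\kappa_*}z\chi_r\de r\le C\eps(p)\chi_0\le C$. A second application of Gr\"onwall's inequality to \eqref{eq:v} gives $v\ge c\eps(p)$ at $r=0$. There we conclude that
\[
\frac{\hat g(0)}{\hat g(p)}-1=\frac{\chi_0v}{1-z}\asymp\frac{\eps(p)}{\muc-\mu}.
\]
This completes the proof of Theorem~\ref{thm:BEC}. \qed

\end{document}
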